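\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Y}{\mathcal Y}
\newcommand{\C}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\R}{\mathcal R}
\newcommand{\N}{\mathrm N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bx}{\mathbf x}
\newcommand{\bp}{\mathbf p}

\begin{document}

\title{Commutators in $\SL_3$ and a cubic surface}
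\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every element of $\SL_3(\Z)$ is a commutator, and in fact a product of two conjugate elements of order three. This settles the case $n=3$ of a problem of Shalev. The solutions come from a strong approximation theorem for the cubic surface $y^3=x^2+x+1+xyz$, on which quadratic reciprocity is the only obstruction. The proofs are unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given an element $Z$ of a group $\Gamma$, we ask for $X,Y\in\Gamma$ with
\begin{equation}\label{comm}
XYX^{-1}Y^{-1}=Z .
\end{equation}
In a non-abelian finite simple group there is always a solution \cite{LOST}. The same holds in $\SL_n$ over a local ring if the residue field has more than $n+1$ elements and the reduction of $Z$ is not scalar \cite{AGKS}. In an arithmetic group \eqref{comm} is a diophantine equation, and much less is understood. Ghosh, Meiri and Sarnak \cite{GMS} studied it in $\SL_2$ over rings of $S$-integers. They proved a profinite Hasse principle over $\Z$, found Hasse failures over certain rings $\Z[1/\ell]$, and asked whether \eqref{comm} is ever solvable for all $Z$.

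In higher rank the basic question is due to Shalev \cite[Problem 1.4]{Sh}: is every element of $\SL_n(\Z)$, $n\ge3$, a commutator? Bounded generation \cite{CK} shows that a bounded number of commutators suffices. Newman \cite{New} obtained the bound $40+O(\log n)$, and Dennis and Vaserstein \cite{DV} the bound six for large $n$. Such arguments use the room available in large matrices. For $n=3$ there is no such room, and even the bound two is listed as open in \cite[\S6.2]{HSVZ}. We prove the following.

\begin{enumerate}[label=(\Roman*).]
\item Every element of $\SL_3(\Z)$ is a commutator. More precisely, it is a product of two conjugate elements of order three (Theorem \ref{main}).
\item The affine cubic surface
\begin{equation}\label{surf}
\Y:\qquad y^3=x^2+x+1+xyz
\end{equation}
satisfies strong approximation over $\Q$ away from the real place, subject to one explicit Brauer--Manin condition (Theorem \ref{approx}).
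\end{enumerate}

We deduce (I) from (II) in Section \ref{sec2}. As in \cite{GMS}, the commutator equation is brought down to a cubic surface. We look for $X$ of order three such that $ZX$ also has order three. Once the fixed vector of $X$ is prescribed, these $X$ are parametrized by $\Y$. The surface does not depend on $Z$, which enters only through $p$-adic conditions at finitely many primes. We show that these conditions can be met locally, and that the fixed vector can be chosen so as to avoid the obstruction in (II).

The proof of (II) is analytic. The surface $\Y$ belongs to a family of log K3 surfaces studied by Mordell \cite{Mor}; see \cite{KV} for its geometry. The analogue of (II) is false for the Markoff surfaces of \cite{GS,GMS}, see \cite{CWX}. Harpaz \cite{Har} proved the existence of integral points on certain log K3 surfaces fibred in conics, by a $2$-descent. Our surface is also fibred in conics (Section \ref{sec3}), but the obstruction on a fibre is an element of the class group of a real quadratic order, and it has no reason to be $2$-torsion.

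In related problems such class groups are made trivial by assuming a form of Artin's primitive root conjecture \cite{CW}. We only make them small. By choosing the quadratic field among $(\log B)^{O(1)}$ candidates, we ensure that most fibres of height about $B^2$ have class number at most $\exp(3(\log B)^{0.7})$. We then force the fibre to degenerate at about $(\log B)^{0.8}$ small primes. Each of these primes offers two local solutions, which differ by a prime ideal. The heart of the proof (Section \ref{sec4}) is to show that the subset products of these ideals fill the class group, up to one genus character. The difficulty is that the class group itself depends on the chosen primes.

Several ingredients have known models. The count in Lemma \ref{field} adapts arguments of Gupta--Murty \cite{GM}, Heath-Brown \cite{HB} and Erd\H os--Murty \cite{EM} to units of different fields. Random subset products go back to Erd\H os and R\'enyi \cite{ER}, and the level of distribution in Appendix \ref{appA} is modelled on Fouvry--Iwaniec \cite{FoI}. The choice of the fixed vector resembles a step in the theorem of Laffey and Reams \cite{LR} on additive commutators, and the block factorization in Lemma \ref{three} is that of Sourour \cite{Sou}.

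We do not treat $n>3$, and the decision problem for $\SL_2$ raised in \cite{GMS} remains open. The proof uses Siegel's theorem and gives no bound for the size of $X$ and $Y$.

\section{The commutator word in $\SL_3(\Z)$}\label{sec2}

\begin{notation}\
\begin{enumerate}
\item $(\cdot,\cdot)_p$ is the Hilbert symbol. For a finite set of primes $\Sigma$, we put $\Z_\Sigma=\Z[1/p:p\in\Sigma]$.
\item A \emph{rotation} is a $3\times3$ matrix with characteristic polynomial $t^3-1$. The \emph{type} of a rotation $X$ over $\Z$ or $\Z_3$ is the rank of $X-I$ modulo $3$.
\item A matrix is \emph{cyclic} over a field if it has a cyclic vector.
\end{enumerate}
\end{notation}

A rotation makes $\Z^3$ into either $\Z[t]/(t^3-1)$ or $\Z\oplus\Z[t]/(t^2+t+1)$, by \cite{Rei}. These have types $2$ and $1$. Since $\GL_3(\Z)=\pm\SL_3(\Z)$, two integral rotations of the same type are conjugate in $\SL_3(\Z)$.

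\begin{theorem}\label{main}
For every $Z\in\SL_3(\Z)$ there is a rotation $X\in\SL_3(\Z)$ such that $ZX$ is a rotation of the same type. Consequently $Z$ is a commutator in $\SL_3(\Z)$, and is a product of two conjugate elements of order three.
\end{theorem}

\begin{theorem}\label{approx}
Let $\Sigma$ be a finite set of primes containing $2$ and $3$. For $p\in\Sigma$ let $\bx_p=(x_p,y_p,z_p)\in\Y(\Q_p)$ with $x_py_p\ne0$, and put
\[
\epsilon_1=\prod_{p\in\Sigma}(-3,y_p)_p,\qquad \epsilon_2=\prod_{p\in\Sigma}(x_p,y_p)_p .
\]
Then $(\bx_p)$ lies in the closure of $\Y(\Z_\Sigma)$ in $\prod_{p\in\Sigma}\Y(\Q_p)$ if and only if $(\epsilon_1,\epsilon_2)\ne(1,-1)$.
\end{theorem}

Theorem \ref{approx} is proved in Sections \ref{sec3} and \ref{sec4}. Two propositions connect it with Theorem \ref{main}. Let $t^3-t_1t^2+t_2t-1$ be the characteristic polynomial of $Z$, and put $\Delta(\xi)=\det(\xi,Z\xi,Z^{-1}\xi)$. If $\Delta(\xi)\neq0$ and $\bx=(x,y,z)\in\Y$, let $X(\xi,\bx)$ be the linear map whose matrix in the basis $\xi,Z\xi,Z^{-1}\xi$ is
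\begin{equation}\label{Xmat}
\begin{bmatrix}1&-y-t_1x&t_2-t_1y-z\\0&x&y\\0&xz-y^2&-1-x\end{bmatrix}.
\end{equation}

\begin{proposition}\label{lift}
Let $k$ be a field of characteristic zero, and let $\xi\in k^3$ with $\Delta(\xi)\ne0$. Then $\bx\mapsto X(\xi,\bx)$ is a bijection from $\Y(k)$ onto the set of rotations $X$ over $k$ such that $X\xi=\xi$ and $ZX$ is a rotation.
\end{proposition}

\begin{proposition}\label{local}
Let $Z\in\SL_3(\Z)$ be cyclic over $\Q$. There are $\xi\in\Z^3$ with $\Delta(\xi)\ne0$, and points $\bx_p\in\Y(\Q_p)$ with $x_py_p\neq0$, such that
\begin{enumerate}[label=\upshape(\alph*)]
\item $X(\xi,\bx_p)\in\SL_3(\Z_p)$ for every prime $p$;
\item $X(\xi,\bx_3)$ and $ZX(\xi,\bx_3)$ have the same type;
\item $\prod_{p\mid 6\Delta(\xi)}(-3,y_p)_p=-1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $Z$ is cyclic over $\Q$. Take $\xi$ and the $\bx_p$ from Proposition \ref{local}, and let $\Sigma$ be the set of primes dividing $6\Delta(\xi)$. By (c) and Theorem \ref{approx}, there is $\bx\in\Y(\Z_\Sigma)$ as close as we like to $\bx_p$ for each $p\in\Sigma$. Conditions (a) and (b) are open, so they hold for $X=X(\xi,\bx)$ at these primes. For $p\notin\Sigma$ the vectors $\xi,Z\xi,Z^{-1}\xi$ are a basis of $\Z_p^3$, so $X$ is $p$-integral by \eqref{Xmat}. Thus $X$ is as required.

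If $Z$ is not cyclic, it has an eigenvalue $\pm1$ with an eigenspace of dimension at least two. So it is conjugate in $\GL_3(\Z)$ to some $I+mE_{13}$, or it is an involution. In the first case take $X=\diag(1,\left[\begin{smallmatrix}1&1\\-3&-2\end{smallmatrix}\right])$; then $X$ and $ZX$ are rotations of type $1$. There are two classes of involutions. They are given by $\diag(1,-1,-1)$ acting on $\Z^3$ and on the lattice of vectors with even coordinate sum. A cyclic permutation $X$ of the coordinates preserves both lattices, and $ZX$ is conjugate to $X$ in the group $\langle Z,X\rangle\cong A_4$.

In all cases $ZX=YXY^{-1}$ for some $Y\in\SL_3(\Z)$, so $Z=YXY^{-1}X^{-1}$. Finally $X^{-1}$ has the same type as $X$, so the two factors of $Z=(ZX)X^{-1}$ are conjugate.
\end{proof}

\begin{remark}
It follows that the word map $(X,Y)\mapsto X^mY^m$ is onto $\SL_3(\Z)$ whenever $3\nmid m$. It also follows that every element of $\SL_2(\Z)$ becomes a commutator in $\SL_3(\Z)$.
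\end{remark}

\subsection{Proof of Proposition \ref{lift}}
In the basis $\xi,Z\xi,Z^{-1}\xi$, the matrix $Z$ and a general rotation fixing $\xi$ are
\[
Z=\begin{bmatrix}0&-t_2&1\\1&t_1&0\\0&1&0\end{bmatrix},\qquad
X=\begin{bmatrix}1&x'&t_2-t_1y-z\\0&x&y\\0&c&-1-x\end{bmatrix},
\]
where $x^2+x+1+yc=0$. The trace of $ZX$ vanishes exactly when $x'=-y-t_1x$. In that case the sum of the principal $2\times2$ minors of $ZX$ is $xz-y^2-c$. Substituting $c=xz-y^2$ in $x^2+x+1+yc=0$ gives \eqref{surf}. \qed

\subsection{Proof of Proposition \ref{local}}
Write $Z=\lambda I+NW$, where $\lambda\in\Z$, $N\ge1$, and the integral matrix $W$ is not scalar modulo any prime. We call $\xi$ \emph{good at $p$} if $\xi$ and $W\xi$ are independent modulo $p$.

\begin{lemma}\label{linear}
If $\xi$ is good at $p$, there is a rotation $X\in\SL_3(\Z_p)$ fixing $\xi$ such that $ZX$ is a rotation.
\end{lemma}

\begin{proof}
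The images of $Z\xi$ and $Z^{-1}\xi$ in $\Lambda=\Z_p^3/\Z_p\xi$ are $N\zeta$ and $N\zeta'$, with $\zeta,\zeta'$ primitive. Indeed, this is clear if $p\nmid N$, and $\zeta'\equiv-\lambda^{-2}\zeta\pmod p$ if $p\mid N$. Choose $A\in\SL(\Lambda)$ of trace $-1$ such that $A\zeta,\zeta'$ is a basis of $\Lambda$. For example, take $\left[\begin{smallmatrix}-1&-1\\1&0\end{smallmatrix}\right]$ in the basis $\zeta,\zeta'$ if this is a basis, and otherwise in any basis beginning with $\zeta$.

Let $X_0$ fix $\xi$ and induce $A$. Put $X=X_0+\xi\otimes\mu$, where $\mu$ is a linear form on $\Lambda$. Then $X$ is a rotation, and
\begin{align*}
\Tr(ZX)&=\Tr(ZX_0)+N\mu(\zeta),\\
\Tr(Z^{-1}X^{-1})&=\Tr(Z^{-1}X_0^{-1})-N\mu(A^{-1}\zeta').
\end{align*}
The traces on the right are divisible by $N$, because $Z$ is scalar modulo $N$ and $\Tr X_0^{\pm1}=0$. Since $\zeta,A^{-1}\zeta'$ is a basis, exactly one $\mu$ makes both left sides vanish.
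\end{proof}

\begin{lemma}\label{three}
There are $\xi_0\in\Z^3$, good at $3$ and with $\Delta(\xi_0)\neq0$, and a rotation $X\in\SL_3(\Z_3)$ fixing $\xi_0$, such that $ZX$ is a rotation of the same type as $X$.
\end{lemma}

\begin{proof}
We only prescribe $\xi_0$ modulo $3$, so $\Delta(\xi_0)\ne0$ can always be arranged. Modulo $3$, the matrix $Z$ is the identity, or cyclic, or conjugate to $\diag(1,-1,-1)$, or a transvection.

\emph{The identity.} Take any $\xi_0$ good at $3$ and apply Lemma \ref{linear}. Then $ZX\equiv X\pmod 3$.

\emph{$Z$ cyclic.} Take $\xi_0$ with $3\nmid\Delta(\xi_0)$. Put $X=X(\xi_0,\bx)$ with $\bx=(1,1,-2)$ or $(1,-1,4)$, chosen so that $y\not\equiv-t_1\pmod3$. By \eqref{Xmat}, $X$ has type $2$. We also have
\begin{equation}\label{cyc}
\det(\xi_0,ZX\xi_0,(ZX)^2\xi_0)=\det(Z^{-1}\xi_0,\xi_0,XZ\xi_0)=x\Delta(\xi_0).
\end{equation}
So $ZX$ is cyclic modulo $3$, and has type $2$.

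\emph{$Z\equiv\diag(1,-1,-1)$.} Take $\xi_0\equiv(1,1,1)$, and let $\bar X$ be a cyclic permutation matrix. Modulo $3$, both $\bar X$ and $Z\bar X$ are rotations with $\bar X-I$ and $Z\bar X-I$ of rank $2$, and $\xi_0$ is a cyclic vector for $Z\bar X$. In the proof of Lemma \ref{linear}, let $A$ lift the map induced by $\bar X$. This is allowed by the first equality in \eqref{cyc}. The form $\mu$ is unique modulo $3$ as well, so $X\equiv\bar X$.

\emph{A transvection.} Take $\xi_0$ not fixed modulo $3$. Complete $\xi_0,\,Z\xi_0-\xi_0$ to a basis of $\Z_3^3$ by a vector $\xi'$ that is fixed modulo $3$. For $t\in\Z_3$, use the basis $\xi_0,\,Z\xi_0-\xi_0,\,\xi'+t\xi_0$. In it,
\[
Z=\begin{bmatrix}1&\mu_t\\ c&S_t+c\mu_t\end{bmatrix},\qquad c=\begin{bmatrix}1\\0\end{bmatrix},\qquad S_t=\begin{bmatrix}1&t\\0&1\end{bmatrix}S_0,
\]
with $\mu_t\equiv0$ and $S_0\equiv I\pmod 3$, and $\det S_0=1$. Take $A=\left[\begin{smallmatrix}1&\pm1\\\mp3&-2\end{smallmatrix}\right]$, with the sign chosen so that $(S_0A)_{21}$ has valuation exactly one. We have $\Tr(S_tA)=\Tr(S_0A)+t(S_0A)_{21}$ and $\Tr(S_0A)\equiv-1\pmod 3$. So $\Tr(S_tA)=-1$ for some $t\in\Z_3$. Then
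\[
X=\begin{bmatrix}1&-\mu_tA\\0&A\end{bmatrix}\quad\text{and}\quad ZX=\begin{bmatrix}1&0\\c&S_tA\end{bmatrix}
\]
are rotations. Both have type $1$, since $A$ and $S_tA$ are upper unitriangular modulo $3$.
\end{proof}

We now prove the proposition. The surface $\Y$ is smooth in characteristic zero, so the points with $xy\ne0$ are dense in $\Y(\Q_p)$. By Lemma \ref{three} and Proposition \ref{lift}, there is $\bx_3$ with $x_3y_3\ne0$ satisfying (a) and (b) for $\xi_0$. Fix $r\geq1$ so large that, for all $\xi\equiv\xi_0\pmod{3^r}$, the same $\bx_3$ satisfies (a) and (b), and $\Delta(\xi)/\Delta(\xi_0)$ is a square in $\Q_3^\times$.

We claim that there is $\xi\equiv\xi_0\pmod{3^r}$, good at every prime, with $\Delta(\xi)$ of either given sign. The set $\Pi$ of primes at which $\xi_0$ is not good is finite. Since $Z$ is cyclic, it has finitely many eigenlines over $\overline\Q$. So we can choose $\xi_1\in\Z^3$ such that $\Delta(\xi_1)\ne0$, the vectors $\xi_0,\xi_1$ span a plane containing no eigenline, and $\xi_0+\xi_1$ is good at all $p\in\Pi$. Put $\xi=\xi_0+t\xi_1$. The coordinates of $\xi\wedge W\xi$ are polynomials in $t$ without a common root, so the ideal they generate in $\Z[t]$ contains an integer $N'\ne0$. Take $t\equiv1$ modulo the primes in $\Pi$, and $t\equiv0$ modulo $3^r$ and the other prime factors of $N'$. Then $\xi$ is good everywhere. As $\Delta(\xi)\sim t^3\Delta(\xi_1)$ for large $|t|$, the claim follows.

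For such a $\xi$, Lemma \ref{linear} gives points $\bx_p$ satisfying (a) for all $p\ne3$. With $X=X(\xi,\bx_p)$ we have
\[
y_p\Delta(\xi)=\det(\xi,XZ^{-1}\xi,Z^{-1}\xi).
\]
The right side is a value of an integral binary form of discriminant $-3$ on $\Z_p^3/\Z_p\xi$. It therefore has even valuation if $p\equiv2\pmod3$. Hence $(-3,y_p)_p=(-3,\Delta(\xi))_p$ for all $p\ne3$. By reciprocity, the product in (c) equals $(-3,y_3\Delta(\xi_0))_3\operatorname{sgn}\Delta(\xi)$. We choose the sign that makes it $-1$. \qed

\section{Strong approximation}\label{sec3}

\subsection{The conics}
Let $k$ be a field of characteristic zero and $\tau\in k\setminus\{-2,-1,2\}$. The conic
\begin{equation}\label{conic}
\C_\tau:\qquad x^2+y^2+\tau xy+x+y+1=0
\end{equation}
has discriminant $-2(\tau-2)(\tau+1)$. It embeds in $\Y$ by $z=-1-x-\tau(y-1)$. Each point of $\Y$ with $xy\ne0$ satisfies \eqref{conic} for exactly one $\tau$. Put
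\[
S=\begin{bmatrix}\tau&-1\\1&0\end{bmatrix},\qquad J=\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad A=\begin{bmatrix}x&y\\\tau x+y+1&-1-x\end{bmatrix}.
\]
The points of $\C_\tau$ correspond in this way to the $A\in\SL_2$ with $\Tr A=\Tr(SA)=-1$. The matrix $J$ acts on the quadratic algebra $k[S]$ by its conjugation $\beta\mapsto\bar\beta$. So these $A$ are exactly the matrices
\begin{equation}\label{eta}
A=-(I+S)^{-1}+\eta J,\qquad \eta\in k[S],\qquad \N\eta=-\frac{\tau+1}{\tau+2}.
\end{equation}
Conjugating $A$ by $\beta\in k[S]^\times$ multiplies $\eta$ by $\beta/\bar\beta$. We write this action as $\bx\mapsto\beta\bx$. It is transitive on $\C_\tau(k)$ by Hilbert's Theorem 90.

\begin{lemma}\label{symbols}
Let $k=\Q_p$ and $\bx'=\beta\bx$, with $xy\neq0$ and $x'y'\ne0$. Then
\[
(-3,y')_p=(-3,y)_p(-3,\N\beta)_p,\qquad (x',y')_p=(x,y)_p(\tau+2,\N\beta)_p.
\]
\end{lemma}

\begin{proof}
The map $\beta\mapsto\beta\bx$ identifies the projective line of $k[S]$ with the closure of $\C_\tau$. The points at infinity are the zeros of $\N\beta$. Where $x=0$ or $y=0$, the other coordinate is a primitive cube root of unity. So the quaternion algebras $(-3,y)$ and $(x,y)$ are unramified on $\C_\tau$.

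At infinity $x$ and $y$ have simple poles, and the residues are $-3$ and $\rho=-y/x$. Here $\rho+\rho^{-1}=\tau$, so $\rho=(1+\rho)^2/(\tau+2)$. Thus the residues agree with those of $(-3,\N\beta)$ and $(\tau+2,\N\beta)$. An unramified Brauer class on $\mathbb P^1_k$ is constant, and we find the constants by taking $\beta=1$.
\end{proof}

\subsection{Choosing a fibre}
Let $K$ be a real quadratic field with ring of integers $\cO$, and put $\cO_p=\cO\otimes\Z_p$. For $\delta\in\Q^\times$ let $\chi_\delta$ be the Hecke character $\beta\mapsto\prod_{p\le\infty}(\delta,\N\beta_p)_p$ of $K$. It is trivial at infinity exactly when $\delta>0$.

\begin{proposition}\label{key}
Let $\Sigma\supset\{2,3\}$ be a finite set of primes. Let $a,b,N_1,N_2$ be positive integers with all prime factors in $\Sigma$, where $4\prod_{p\in\Sigma}p$ divides $N_1$ and $N_2$. Fix $\varpi_0$ prime to $N_1$, and fix a sign.

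Then there are a prime $\varpi\equiv\varpi_0\pmod{N_1}$, a prime $v\equiv1\pmod3$ not dividing $N_1\varpi$, and an integer $u\equiv v\pmod{N_1}$ with $0<u<v$, having the properties below. Put
\[
D=a\varpi,\quad K=\Q(\sqrt D),\quad n=Du^2-b^2v^2,\quad F=3Du^2+b^2v^2,\quad f=N_2uv|n|.
\]
Put $U_p=(\Z_p+f\cO_p)^\times$, except that $U_v$ is the group generated by $(\Z_v+f\cO_v)^\times$ and $\sqrt D$. Let $G$ be the quotient of the finite ideles of $K$ by $K^\times\prod_pU_p$, and let $\delta$ be the positive one of $n$ and $-3n$.
\begin{enumerate}[label=\upshape(\alph*)]
\item $n$ has the given sign.
\item Outside $\Sigma$, the number $F$ has at most one prime factor $\equiv2\pmod3$, counted with multiplicity.
\item There are primes $\fp_1,\dots,\fp_s$ of $K$, lying over distinct split primes $p_i\mid F$ outside $\Sigma$, such that every finite idele $\beta$ with $\chi_\delta(\beta)=1$ has the same class in $G$ as a product $\prod_{i\in I}\fp_i$, for some $I\subset\{1,\dots,s\}$.
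\end{enumerate}
\end{proposition}

Outside $\Sigma$, the number $n$ is prime to $Duv$, and $F$ is prime to $Duvn$. We use this without comment.

\subsection{Proof of Theorem \ref{approx}}
Let $p\ge5$ and consider a point of $\Y(\Z_p)$ with $xy\ne0$. If $p\mid y$, then $x$ and $-3$ are non-zero squares modulo $p$. If $p\mid x$, then $y$ is. Hence
\begin{equation}\label{unram}
(-3,y)_p=(x,y)_p=1 .
\end{equation}
For a point of $\Y(\Z_\Sigma)$ close to $(\bx_p)$, reciprocity gives $\epsilon_1=(-3,y)_\infty$ and $\epsilon_2=(x,y)_\infty$. If $\epsilon_2=-1$ then $y<0$, so $\epsilon_1=-1$. The condition is therefore necessary.

Conversely, assume $(\epsilon_1,\epsilon_2)\ne(1,-1)$. After a small perturbation, $\bx_p\in\C_{\tau_p}$ with $\tau_p\notin\{-2,-1,2\}$. We shall take $\tau=2(Du^2+b^2v^2)/n$ as in Proposition \ref{key}, so that
\begin{equation}\label{tau}
\tau+2=\frac{4Du^2}{n},\qquad \tau-2=\frac{4b^2v^2}{n},\qquad \tau+1=\frac Fn .
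\end{equation}
We identify $\Q[S]$ with $K$ by $S=(bv+u\sqrt D)^2/n$.

\smallskip\noindent\emph{The data.} We have $(\tau+2)/(\tau-2)=ab^{-2}\varpi(u/v)^2$. So $a,b,N_1,\varpi_0$ can be chosen to force $\tau$ as close as we like to $\tau_p$, for all $p\in\Sigma$. We may then move $\bx_p$ slightly so that it lies on $\C_\tau$. For $\tau$ near $\tau_p$, the maximal order of $\Q_p[S]$ stays in a bounded set of matrices. So if $N_2$ is sufficiently divisible, $U_p$ moves $\bx_p$ as little as we like. We ask for $n>0$ if $\epsilon_2=1$. Otherwise $\epsilon_1=\epsilon_2=-1$, and we ask for $n<0$.

\smallskip\noindent\emph{Primes outside $\Sigma$.} Call a point of $\C_\tau(\Q_p)$ \emph{admissible} if $x,y\in\Z_p$ and $y\equiv1\pmod{n\Z_p}$. Then $z$ and $A$ are $p$-integral too. If $p\nmid nDu$, then by \eqref{eta} a point is admissible exactly when $\eta\in\Z_p[S]$.

The group $U_p$ preserves admissibility. Indeed $\Z_p+f\cO_p=\Z_p[n^2S]$ consists of integral matrices that are scalar modulo $n$, and at $p=v$ the element $\sqrt D$ only changes the sign of $\eta$.

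Admissible points exist in the following cases.
\begin{itemize}
\item If $p\mid n$, take $y=1$ and let $x$ be the root of $x^2+(\tau+1)x+3$ in $\Z_p$.
\item If $p\nmid n$ and $p\equiv1\pmod 3$, take $x=0$ and let $y$ be a primitive cube root of unity.
\item If $p\nmid nF$ and $p\equiv2\pmod3$, then $p\ne v$, so the conic is smooth modulo $p$. Apply Hensel's lemma.
\end{itemize}
By (b), this leaves at most one prime $p\equiv2\pmod 3$, and it divides $F$ exactly once. It would be inert in $K$, because $\tau^2-4\equiv-3\pmod p$. So $\C_\tau(\Q_p)$ would be empty by \eqref{eta}. But $\C_\tau$ has points at all other places, including the real one since $|\tau|>2$. A conic cannot fail to have points at exactly one place, so there is no such prime. By the Hasse principle there is $\bx_0\in\C_\tau(\Q)$ with $x_0y_0\neq0$.

\smallskip\noindent\emph{Gluing.} For each $p\notin\Sigma$ choose an admissible $\bx_p$ with $x_py_p\neq0$, equal to $\bx_0$ for almost all $p$. At $p=p_i$ we have $\Z_p[S]=\cO_p\cong\Z_p\times\Z_p$ and $p\mid\N\eta$. There we take $\eta$ to be a unit at $\fp_i$. If $\pi_i\in\cO_p$ generates $\fp_i\cO_p$, then $\pi_i\bx_p$ is also admissible.

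Write $\bx_p=\beta_p\bx_0$ for all $p$, where $\beta=(\beta_p)$ is a finite idele. By \eqref{tau}, $\chi_n=\chi_{\tau+2}$. Lemma \ref{symbols}, \eqref{unram} and reciprocity give
\[
\chi_\delta(\beta)=\begin{cases}\epsilon_2\,(x_0,y_0)_\infty&\text{if }n>0,\\ \epsilon_1\epsilon_2\,(-3x_0,y_0)_\infty&\text{if }n<0.\end{cases}
\]
By \eqref{conic}, $\tau x_0y_0<0$, and $\tau$ has the sign of $n$. So the real symbol is $1$ in both cases, and $\chi_\delta(\beta)=1$.

Applying (c) to $\beta^{-1}$, we find $I$ and $\beta_0\in K^\times$ with $\beta_0\in\beta\prod_{i\in I}\pi_i\cdot\prod_pU_p$. The rational point $\beta_0\bx_0$ is admissible at every $p\notin\Sigma$, and is close to $\bx_p$ at every $p\in\Sigma$. \qed

\section{Class groups of real quadratic orders}\label{sec4}

This section proves Proposition \ref{key}. Implied constants may depend on its data.

\begin{notation}
Let $B$ be large, and put $L=\log B$ and
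\[
H=e^{L^{0.01}},\quad w=e^{L^{0.6}},\quad M=e^{L^{0.7}},\quad s=\lfloor L^{0.8}\rfloor,\quad Q=e^{L^{0.9}} .
\]
An integer is \emph{smooth} if it has no prime factor above $w$. For $j\ge1$ put $T(j)=(\cO/j\cO)^\times/(\Z/j\Z)^\times$. Its order divides $\Phi(j)=j\prod_{p\mid j}(p^2-1)$. For a prime $p\nmid2D$, the group $T(p)$ is cyclic of order $p-(\frac Dp)$. We let $\varepsilon$ be the least unit of $K$ of norm one with $\varepsilon>1$.
\end{notation}

\subsection{Choice of the field}
Call a prime $p$ \emph{deficient} if $\varepsilon$ is an $\ell$-th power in $T(p)$ for some prime $\ell>w$ dividing $|T(p)|$.

\begin{lemma}\label{field}
There is a prime $\varpi\equiv\varpi_0\pmod{N_1}$ in $[L^{30},2L^{30}]$ such that, for $D=a\varpi$, the sum of $1/p$ over the deficient primes $p\le B^3$ is $\ll L^{-27}$.
\end{lemma}

\begin{proof}
There are $\gg L^{30}/\log L$ candidates for $\varpi$. Each has $\log\varepsilon\ll L^{16}$ by the class number formula. Let $X\le B^3$ and $k=\lceil L^{1/2}\rceil$. Suppose $p\le X$ is deficient for more than $kL$ candidates. Since $p^2-1$ has at most $L$ prime factors above $w$, there are $k$ candidates with the same $\ell$. Their units satisfy $\varepsilon_i^{2(p\pm1)/\ell}\equiv1\pmod p$, with the same sign.

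Modulo a prime above $p$ in the compositum of the $k$ fields, these units therefore generate a group of order at most $4X/w$. Put $E=(4X/w)^{1/k}$. By the pigeonhole principle, $p$ divides the norm of $\prod\varepsilon_i^{m_i}-1$ for some integers $|m_i|\le E$, not all zero. This norm is non-zero, because for each $i$ some automorphism inverts $\varepsilon_i$ and fixes the other units. It has $\ll2^kkEL^{16}$ prime factors. So the number of such $p$ is
\[
\ll(2L^{30})^k(3E)^k\,2^kkEL^{16}\ll\frac Xw\exp\big(O(L^{1/2}\log L)\big)\ll\frac X{\sqrt w}.
\]
Hence there are $\ll L^{3/2}X$ pairs $(\varpi,p)$ with $p\le X$ deficient. Now use partial summation and average over $\varpi$.
\end{proof}

We fix this $D$ from now on. Define two sets of primes that are not deficient:
\begin{itemize}
\item $\mathcal V$ consists of those $v\in[B,2B]$ with $v\equiv1\pmod 3$ and $(\frac Dv)=-1$, such that $(v+1)/2$ has no prime factor below $B^{1/5}$;
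\item $\mathcal Q$ consists of those $q\in[Q,2Q]$ with $(\frac Dq)=1$, such that $(q-1)/2$ has no prime factor below $Q^{1/5}$.
\end{itemize}
We use a standard consequence of the linear sieve and the Bombieri--Vinogradov theorem \cite{FI}. Let $4\mid m$ and $m\le(\log X)^{O(1)}$, and let $c$ and $(c\pm1)/2$ be prime to $m$. Then $\gg X/(\varphi(m)\log^2X)$ primes $p\in[X,2X]$ satisfy $p\equiv c\pmod m$ and have $(p\pm1)/2$ free of prime factors below $X^{1/5}$. For $m=24D$, a positive proportion of the reduced classes $c$ meet the congruence conditions defining $\mathcal V$, and likewise $\mathcal Q$. Removing the deficient primes by Lemma \ref{field}, we get
\begin{equation}\label{VQ}
|\mathcal V|\gg B/L^2,\qquad|\mathcal Q|\gg Q/L^2.
\end{equation}

\begin{definition}
A prime $\ell>w$ is a \emph{mark} of $j$ if $\ell$ divides $|T(p)|$ for some prime $p\mid j$. An integer $j\le B^3$ is \emph{ordinary} if
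\begin{enumerate}[label=(\roman*)]
\item it has no deficient prime factor;
\item no prime above $w$ divides it twice, and no two of its prime factors share a mark;
\item the smooth part of $\Phi(j)$ is at most $M$.
\end{enumerate}
\end{definition}

An integer $j\le B^3$ has at most $L$ marks. For $d\ge3$ and $X\le B^3$, the number of $j\le X$ with a prime factor $\equiv\pm1\pmod d$ is $\ll XL/d$. In particular, this bounds the number of $j\leq X$ with a given mark.

\begin{lemma}\label{ordinary}
For $X\le B^3$, all but $O(XL^{-27})$ integers $j\le X$ are ordinary.
\end{lemma}

\begin{proof}
Condition (i) is covered by Lemma \ref{field}. Condition (ii) fails for $\ll X\sum_{\ell>w}L^2/\ell^2$ integers. Condition (iii) holds if $j$ has at most $L^{0.05}$ prime factors, and if $j$ and all $p\pm1$ with $p\mid j$ have smooth part at most $\exp(L^{0.64})$. The first requirement fails for $\ll XL\,2^{-L^{0.05}}$ integers, by the mean value of the divisor function. By Rankin's trick with exponent $1/\log w$, the sum of $1/d$ over smooth $d>\exp(L^{0.64})$ is $\ll L^{O(1)}\exp(-L^{0.04})$. This deals with the second.
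\end{proof}

\subsection{Characters}
By a \emph{character} we now mean a primitive Hecke character of $K$, of finite order, that is trivial on the ideles of $\Q$. Its \emph{conductor} $f(\chi)$ is the least $j\ge1$ such that $\chi$ is trivial on $\prod_p(\Z_p+j\cO_p)^\times$. The narrow class number of $K$ is $\ll D$. So there are $\ll D|T(j)|\ll Dj^2$ characters of conductor dividing $j$. The number of these with smooth order is at most $O(D)$ times the smooth part of $|T(j)|$.

Let $\mathcal P$ be the set of primes of $K$ whose norm is a prime $p\in[H,2H]$ with $p\equiv1\pmod 3$. By the Siegel--Walfisz theorem, $|\mathcal P|\gg H/\log H$. Call $\chi$ \emph{exceptional} if $\chi\notin\{1,\chi_{-3}\}$, $f(\chi)\le B^3$, and
\[
\Big|\sum_{\fp\in\mathcal P}\chi(\fp)\Big|>\tfrac12|\mathcal P|.
\]

\begin{lemma}\label{exc}
Every exceptional $\chi$ has $f(\chi)>L^{100}$. For $R\ge1$, the sum of $f(\chi)^{-2/5}$ over exceptional $\chi$ with $f(\chi)>R$ is $\ll L^3R^{-3/10}$.
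\end{lemma}

\begin{proof}
If $\psi\ne1$ and $Df(\psi)\le(\log H)^{O(1)}$, then $\sum_{H\le\N\fp\le2H}\psi(\fp)\ll H/\log^2H$. This is the prime ideal theorem with the classical zero-free region \cite[Theorems 5.13 and 5.35]{IK}. Siegel's theorem controls the possible real zero, since the $L$-function of a real $\psi$ is a product of two Dirichlet $L$-functions. Taking $\psi=\chi$ and $\psi=\chi\chi_{-3}$ gives the first statement.

For the second, let $R\le B^3$, and let $\chi_1,\dots,\chi_m$ be the exceptional characters of conductor at most $R$. Then $m\ll DR^3$. Put $k=\lceil20\log(DR)/\log H\rceil$ and $X=(2H)^k$. The sum $\sum_{\mathfrak a}\chi_i(\mathfrak a)\overline{\chi_j(\mathfrak a)}e^{-\N\mathfrak a/X}$ is $\ll X\log X$ for $i=j$. For $i\neq j$ it is $\ll X^{1/2}(DR)^3$, by the convexity bound. By duality,
\[
\sum_{i\le m}\Big|\sum_{\N\mathfrak a\le X}c_{\mathfrak a}\chi_i(\mathfrak a)\Big|^2\ll X\log X\sum_{\mathfrak a}|c_{\mathfrak a}|^2
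\]
for all coefficients $c_{\mathfrak a}$. Apply this to the $k$-th power of the sum over $\mathcal P$. We get $m(|\mathcal P|/2)^{2k}\ll X\log X\cdot k!\,|\mathcal P|^k$. As $k\log H\ll L$, this gives $m\ll L^{1+2k}\ll L^3R^{1/10}$. Now sum over dyadic ranges.
\end{proof}

Let $\bp=(\fp_1,\dots,\fp_s)$ be uniformly distributed among the tuples in $\mathcal P^s$ whose norms $p_i$ are distinct. These make up a proportion $1-o(1)$ of $\mathcal P^s$. Say that $\chi$ \emph{sticks to} $\bp$ if $\operatorname{Re}\sum_i\chi(\fp_i)\ge0.9s$. Suppose $\chi\notin\{1,\chi_{-3}\}$ has conductor at most $B^3$ and is not exceptional. Then Hoeffding's inequality gives
\begin{equation}\label{stick}
\operatorname{Prob}(\chi\text{ sticks to }\bp)\ll e^{-s/20}.
\end{equation}

\subsection{A family of fibres}
For each norm $p$ of a prime in $\mathcal P$, fix $c_p$ with $3Dc_p^2+b^2\equiv0\pmod p$. Put $U=4bB/\sqrt D$ if $n$ is to be positive, and $U=bB/(4\sqrt D)$ otherwise. For $u\in[U,2U]$ and $v\in[B,2B]$ put
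\[
\vartheta=bv+u\sqrt D,\qquad\text{so that}\quad n=-\N\vartheta .
\]
Then $u<v$, the number $n$ has the required sign, and both conjugates of $\vartheta$ have absolute value $\asymp B$.

Given $\bp$, put $P=\prod_ip_i$. Note that $P\le\exp(2L^{0.81})$. Let $\mathcal T=\mathcal T(\bp)$ be the set of triples $(\fq,u,v)$ such that $\fq$ is a prime of $K$ above some $q\in\mathcal Q$, $v\in\mathcal V$, $u\in[U,2U]$,
\begin{equation}\label{cong}
u\equiv v\pmod{N_1},\qquad u\equiv c_pv\pmod p\ \text{ for }p\mid P,\qquad \fq\mid\vartheta,
\end{equation}
and Proposition \ref{key}(b) holds. Thus $P\mid F$. To each triple we attach
\[
\fn=(\vartheta)\fq^{-1},\qquad m=\N\fn=|n|/q\asymp B^2/Q .
\]
The triple is determined by $\fn$ and $\vartheta$. Put $\Omega=B^2/(P\sqrt D)$.

The third part of the next lemma says that $u$ is almost independent of $\fn$. This is the reason for including the factor $\fq$.

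\begin{lemma}\label{family}
The following hold uniformly in $\bp$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item $|\mathcal T|\gg L^{-6}\Omega$.
\item Each $u$ occurs in $\ll\Omega/U$ triples, and each $\fn$ in $\ll\Omega Q/B^2$ triples.
\item Let $E\subset\mathcal T$. Give each member of $E$ a label, taken from a set of size at most $J$ that depends only on $\fn$. Suppose $\R\subset\Z^2\cap[1,2B]^2$ contains $(u,u')$ whenever two members of $E$, not necessarily distinct, have the same $\fn$ and the same label. Then
\[
(|E|/\Omega)^2\ll JL^{O(1)}\big(|\R|^{1/2}/B+Q^{-1/30}\big).
\]
The same holds with $(v,v')$ in place of $(u,u')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is proved in Appendix \ref{appA}.

(2) Given $u$ and $\fq$, the value of $v$ is determined modulo $Pq$. So $u$ occurs $\ll B/P\asymp\Omega/U$ times. Given $\fn$, the element $\vartheta$ lies in a sublattice of $\fn$ of covolume $\gg\sqrt DPm$ in $K\otimes\mathbb R$. Its non-zero vectors have length at least $\sqrt m$. So there are $\ll B^2/(\sqrt DPm)+B/\sqrt m\ll\Omega Q/B^2$ possibilities.

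(3) We count pairs of triples with the same $\fn$ and with $(u,u')\in\R$. By Minkowski's theorem, each $\fn$ contains some $\alpha\ne0$ with both conjugates $\ll D^{1/4}m^{1/2}$. The integer $j=\N\alpha/m$ is $\ll\sqrt D$, and $(\alpha,j)$ determines $\fn$ up to $L^{O(1)}$ choices. Put $\gamma=\vartheta\bar\alpha/m\in\cO$, so that $\alpha\gamma=j\vartheta$, and define $\gamma'$ from $\vartheta'$ in the same way. Let $\kappa=\sqrt D$. Then
\[
\big(\Tr(\kappa\alpha\gamma),\Tr(\kappa\alpha\gamma')\big)=2Dj\,(u,u').
\]
For $(v,v')$ take $\kappa=1$, and replace $2Dj$ by $2bj$.

In a reduced basis of $\cO$, the left side is $g\alpha$. Here $\alpha$ is an integer vector of length $\ll L^{O(1)}BQ^{-1/2}$. The integer matrix $g$ has entries at most $Y=L^{O(1)}Q^{1/2}$, and it determines $\gamma$ and $\gamma'$. There are $\ll Y^{3.9}\log Y$ such matrices with $|\det g|<Y^{1.9}$. They contribute $\ll L^{O(1)}B^2Q^{0.95}$ pairs.

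For the other matrices, fix $j$ and the class $\alpha_0$ of $\alpha$ modulo $P$. This class is invertible, as $P$ is prime to $jm$. By \eqref{cong}, $\vartheta$ and $\vartheta'$ are congruent modulo $P$ to integer multiples of $\vartheta_0=b+c\sqrt D$, where $c\equiv c_p\pmod p$ for $p\mid P$. So the rows of $g$ lie in $\Z g_0+P\Z^2$, where $g_0$ is the row attached to $\vartheta_0\alpha_0^{-1}\bmod P$. Moreover $g_0\alpha_0\equiv\Tr(\kappa\vartheta_0)$ is prime to $P$. Apply Lemma \ref{spread} with $X=L^{O(1)}B$ to the dilate of $\R$, and sum over $j$ and $\alpha_0$. The total number of pairs is
\[
\ll L^{O(1)}\big(B|\R|^{1/2}QP^{-2}+B^2Q^{0.95}\big).
\]
There are $\ll JLB^2/Q$ choices for $\fn$ together with a label. The result follows from Cauchy's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Call a family of subsets $E(\bp)\subset\mathcal T(\bp)$ \emph{negligible} if the expectation of $|E|/\Omega$ is $\ll L^{-7}$. Every triple satisfies (a) and (b). By Lemma \ref{family}(1), it suffices to show that the triples for which (c) fails form a negligible family. We write $d(\cdot)$ for the divisor function. At most $d(m)$ ideals have norm $m$.

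\smallskip\noindent\emph{Step 1: removing irregular triples.} We remove four negligible families.

First remove the triples for which $u$ or $m$ is not ordinary. By Lemma \ref{ordinary} and Lemma \ref{family}(2), these have $|E|/\Omega\ll L^{-12}$. For $m$ we use Cauchy's inequality and $\sum_{m\le X}d(m)^2\ll XL^3$.

Next remove those for which $f(\chi)\mid N_2um$ for some exceptional $\chi$. In that case a divisor $j\gg f(\chi)^{1/2}$ of $f(\chi)$ divides $u$ or $m$. By Lemma \ref{family}(2), each $\chi$ contributes $\ll Lf(\chi)^{-2/5}$ to $|E|/\Omega$. By Lemma \ref{exc}, the total is $\ll L^{-26}$.

Third, remove those for which $m$ shares a mark with $u$ or with $v$. Use the shared mark as a label in Lemma \ref{family}(3), with $J=L$. Let $\R$ be the set of pairs of integers that share a mark. Then $|\R|\ll B^2L^2/w$, so this family is negligible.

Finally, remove those for which $q\mid m$, or $q$ shares a mark with $u$ or $m$, or $v$ shares a mark with $u$. The primes $q$ and $v$ have at most five marks each, and these are at least $Q^{1/5}$ and $B^{1/5}$ respectively. We count as follows, ignoring the congruences modulo $P$.
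\begin{itemize}
\item For fixed $\fq$, there are $\ll BLQ^{-1/5}$ offending $u$, each with $\ll B/Q$ values of $v$.
\item For fixed $\fq$, there are $\ll B^2L^2Q^{-6/5}$ offending $\fn$, each with $O(1)$ values of $\vartheta$.
\item For fixed $v$, there are $\ll B^{4/5}L$ offending $u$, each with at most $L$ values of $\fq$.
\end{itemize}
The total is $\ll B^2L^2Q^{-1/5}$, which is negligible because $P\sqrt D=Q^{o(1)}$. Note also that $q$ and $v$ never share a mark.

\smallskip\noindent\emph{Step 2: the group $G$ is small.} For a remaining triple,
\[
T(f)=T(N_2m)\times T(u)\times T(v)\times T(q).
\]
A prime $\ell>w$ dividing $|T(f)|$ is a mark of exactly one prime $p\mid f$, and $p$ is not deficient. So the $\ell$-part of $T(f)$ is that of $T(p)$, and is generated by the image of $\varepsilon$. Now $G$ is a quotient of an extension of the class group of $K$ by $T(f)/\langle\varepsilon\rangle$. Hence $|G|$ is smooth, and $|G|\ll DM^2$.

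The smooth parts of $T(v)$ and $T(q)$ have order two. That of $T(v)$ is generated by $\sqrt D$, which lies in $U_v$. So every character of $G$ is unramified at $v$, and is at most quadratic on $T(q)$.

\smallskip\noindent\emph{Step 3: a failure of \textup{(c)} produces a character.} The number of subsets $I$ with $\prod_{i\in I}\fp_i$ in the class of $\beta$ is
\[
\frac1{|G|}\sum_{\chi\in\widehat G}\overline{\chi(\beta)}\prod_{i\le s}(1+\chi(\fp_i)).
\]
Since $n=4Du^2-F$, we have $\chi_n(\fp_i)=\chi_{-3}(\fp_i)=1$. Suppose (c) fails. Then some $\chi\in\widehat G\setminus\{1,\chi_\delta\}$ has $\prod_i\frac12|1+\chi(\fp_i)|\ge1/|G|$. On the unit circle $\frac12|1+\zeta|\le\exp(-|1-\zeta|^2/8)$, so
\begin{equation}\label{close}
\sum_{i\le s}|1-\chi(\fp_i)|^2\le8\log|G|\le s/100 .
\end{equation}

The character $\chi_n$ has conductor dividing $N_2qm$. It is ramified at $q$, since $q$ divides $n$ exactly once. If $\chi$ is ramified at $q$, replace it by $\chi\chi_n$; this preserves \eqref{close}. Now $\chi$ has smooth order and $f(\chi)\mid N_2um$. Moreover $\chi\notin\{1,\chi_{-3}\}$, because $1$ and $\chi_\delta$ are the only members of $\langle\chi_{-3},\chi_n\rangle$ that are trivial at infinity. By Step 1, $\chi$ is not exceptional. Fix such a $\chi$ for each failing triple, and put $u_1=\gcd(f(\chi),u)$.

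\smallskip\noindent\emph{Step 4: the case $u_1\le M^{100}$.} Here $f(\chi)\mid N_2u_1m$. So for given $\fn$, the character $\chi$ lies in a set of size $\ll M^{302}$ that does not depend on $\bp$. It sticks to $\bp$ by \eqref{close}. By \eqref{stick} and Lemma \ref{family}(2), the expectation of $|E|/\Omega$ is $\ll LM^{302}e^{-s/20}$. This is negligible.

\smallskip\noindent\emph{Step 5: the case $u_1>M^{100}$.} Label each triple by the restriction of $\chi$ to $\prod_{p\mid N_2m}\cO_p^\times$. This is a character of $T(N_2m)$ of smooth order, so we may take $J\ll M$. Consider two triples with the same $\fn$ and the same label, with characters $\chi$ and $\chi'$. Then $\psi=\chi\overline{\chi'}$ has smooth order, and
\[
f(\psi)\mid uu',\qquad u_1\mid f(\psi)\gcd(u,u').
\]
By \eqref{close}, $\sum_i|1-\psi(\fp_i)|^2\le s/25$, so $\psi$ sticks to $\bp$. Therefore $(u,u')$ belongs to the set $\R=\R(\bp)$ of pairs of ordinary integers up to $B$ for which one of the following holds:
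\begin{enumerate}[label=(\roman*)]
\item $\gcd(u,u')>M^{50}$;
\item some exceptional $\psi$ has $f(\psi)>M^{50}$ and $f(\psi)\mid uu'$;
\item some non-exceptional $\psi\notin\{1,\chi_{-3}\}$ of smooth order has $f(\psi)\mid uu'$ and sticks to $\bp$.
\end{enumerate}
There are $\ll B^2M^{-50}$ pairs of the first kind. By Lemma \ref{exc}, there are $\ll B^2L^3M^{-15}$ of the second kind. For a given pair there are $\ll DM^2$ candidates for $\psi$ in (iii), and \eqref{stick} applies to each. So the expectation of $|\R|$ is $\ll B^2M^{-14}$. By Lemma \ref{family}(3), the expectation of $(|E|/\Omega)^2$ is $\ll L^{O(1)}M^{-6}$. This family is negligible too, and the proof is complete. \qed

\appendix

\section{The sieve}\label{appA}

We prove Lemma \ref{family}(1). Write $e(t)=\exp(2\pi it)$, and let $\epsilon>0$ be small. Fix $\fq$ and put $R=N_1Pq=B^{o(1)}$. The conditions \eqref{cong} say that $u\equiv cv\pmod R$ for some $c$. Weight the pairs $(u,v)$ with $v\in\mathcal V$ and $u\equiv cv\pmod R$ by $\phi(u/U)$. Here $\phi\neq0$ is a fixed smooth function with $0\le\phi\le1$, supported in $[1,2]$.

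We sift $F$ by the primes $p\equiv2\pmod 3$ not dividing $R\varpi$. Let $d$ be a squarefree product of such primes. It is prime to every $v\in\mathcal V$. So $d\mid F$ exactly when $u\equiv\nu v\pmod d$ for one of the $\varrho(d)$ roots of $3D\nu^2+b^2\equiv0\pmod d$. Write the total weight of the pairs with $d\mid F$ as
\[
\frac{\varrho(d)}d\,\mathcal X+r_d,\qquad\text{where}\quad \mathcal X=\hat\phi(0)\frac{U|\mathcal V|}R .
\]

\begin{lemma}
We have $\sum_{d\le B^{1.1}}|r_d|\ll B^{1.9}$.
\end{lemma}

\begin{proof}
By Poisson summation in $u$,
\[
r_d=\frac U{dR}\sum_{h\ne0}\hat\phi\Big(\frac{hU}{dR}\Big)\sum_\nu\sum_{v\in\mathcal V}e\Big(\frac{hcv\bar d}R\Big)e\Big(\frac{hv\nu}d\Big).
\]
Here $d\bar d\equiv1\pmod R$, and $\nu$ now runs over the roots of $3DR^2\nu^2+b^2$ modulo $d$. Restrict $d$ to a range $[\Delta,2\Delta]$ and to a class modulo $R$. Only the terms with $|h|\le\Delta B^{\epsilon-1}$ matter. So it suffices to show, for each such $h\neq0$ and any $|\lambda_v|\le1$, that
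\begin{equation}\label{LS}
\sum_{d,\nu}\Big|\sum_{v\in\mathcal V}\lambda_ve(hv\nu/d)\Big|\ll\Delta^{5/4}B^{1/2+2\epsilon}.
\end{equation}

We claim that at most $O(\Delta^{1/2}B^\epsilon)$ of the points $\nu/d$ lie within $1/\Delta$ of a given $\sigma$. Choose $1\le k\le\Delta^{1/2}$ and $j$ with $|k\sigma-j|\le\Delta^{-1/2}$. Then $l=k\nu-jd$ satisfies $|l|\le4\Delta^{1/2}$, and $d$ divides the positive integer $3DR^2l^2+b^2k^2$. Since $l$ and $d$ determine $\nu$, the claim follows from the divisor bound.

The frequencies $hv$ are $\ll\Delta B^\epsilon$. So the large sieve bounds the sum of the squares of the inner sums in \eqref{LS} by $O(\Delta^{3/2}B^{1+2\epsilon})$. There are $\ll\Delta B^\epsilon$ pairs $(d,\nu)$, and Cauchy's inequality gives \eqref{LS}.
\end{proof}

We have $\varrho(p)=1+(\frac{-3D}p)\le2$. For the sifting primes below $w$, take the weights $\lambda_1^\pm$ of the fundamental lemma, of level $B^{0.01}$. Their main terms are asymptotic to the expected density.

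For the primes above $w$ the sieve has dimension $1/2$, uniformly in $D$, by the Siegel--Walfisz theorem. In this dimension the $\beta$-sieve has sifting limit $1$ \cite[Chapters 11 and 14]{FI}. So for the primes in $[w,B^{1.01})$ there are weights $\lambda_2^\pm$ of level $B^{1.05}$ whose main terms are both of the order of the expected density, the lower one being positive.

The combination $\lambda_1^+\lambda_2^--(\lambda_1^+-\lambda_1^-)\lambda_2^+$ is a lower bound sieve of level $B^{1.06}$. It shows that the number of pairs with no sifting prime below $B^{1.01}$ dividing $F$ is
\[
\gg\mathcal X\prod_{2<p<B^{1.01}}\Big(1-\frac2p\Big)\gg\frac{\mathcal X}{L^2}\gg\frac{\Omega}{QL^4}.
\]
These pairs satisfy Proposition \ref{key}(b), because $F\ll B^2$ and $F$ is prime to $q\varpi$. Summing over $\fq$ with \eqref{VQ} proves Lemma \ref{family}(1). \qed

\section{Counting matrices}

\begin{lemma}\label{spread}
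Let $P\geq1$ be an integer, let $Y\ge P^{100}$ be large, and let $X\ge Y^{10}$. Let $g_0$ be a row and $\alpha_0$ a column in $\Z^2$, with $g_0\alpha_0$ prime to $P$. Put $\Lambda=\Z g_0+P\Z^2$, and let $\R\subset\Z^2\cap[-X,X]^2$.

Consider the pairs $(g,\alpha)$, where $g$ is a $2\times2$ matrix with rows in $\Lambda$, entries at most $Y$ in absolute value and $|\det g|\ge Y^{1.9}$, and where $\alpha\equiv\alpha_0\pmod P$ and $g\alpha\in\R$. Their number is
\[
\ll X|\R|^{1/2}Y^2P^{-4}\log^2Y .
\]
\end{lemma}

\begin{proof}
Choose a smooth function $\phi\ge0$ on real matrices with $\phi(g)\ge1/|\det g|$ on the given region. We may suppose that it is supported where the entries are at most $2Y$ and $|\det g|\ge Y^{1.9}/2$, and that $\phi\ll1/|\det g|$ and $|\nabla\phi|\ll Y^{-2.8}$. Then $\int\phi\ll Y^2\log^2Y$.

For fixed $g$, the vector $g\alpha$ runs once over the coset $g\alpha_0+Pg\Z^2$, of index $P^2|\det g|$. We detect this coset by characters, indexed by rows $\sigma\in(\Q/\Z)^2$. The count is at most
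\[
\sum_\sigma W(\sigma)\sum_{r\in\R}e(\sigma r),\qquad\text{where}\quad W(\sigma)=\frac1{P^2}\sum_{\substack{g\in\Lambda^2\\P\sigma g\in\Z^2}}\phi(g)e(-\sigma g\alpha_0).
\]
Only $\sigma$ of order at most $8PY^2$ occur, and these points are $1/X$-spaced. By Cauchy's inequality and the two-dimensional large sieve, it suffices to prove that
\begin{equation}\label{W}
\sum_\sigma|W(\sigma)|^2\ll Y^4P^{-8}\log^4Y .
\end{equation}

Let $\sigma$ have order $h$; there are at most $h^2$ such points. As $g$ runs over $\Lambda^2/h\Lambda^2$, the row $\eta=\sigma g$ is uniformly distributed in $h^{-1}\Lambda/\Lambda$. The condition $P\eta\in\Z^2$ defines a subgroup. If $h$ is prime to $P$, this subgroup is trivial. If a prime $p$ divides both $h$ and $P$, the subgroup contains $g_0/p$, on which $e(\eta\alpha_0)\ne1$. So the periodic factor in $W(\sigma)$ has mean $h^{-2}$ or $0$ on $\Lambda^2$. Splitting into cubes of side $hP$ gives
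\[
W(\sigma)\ll P^{-4}h^{-2}Y^2\log^2Y+hY^{1.2}\qquad(h\le Y^{0.3}).
\]

For any $h$, the condition $P\sigma g\in\Z^2$ puts both columns of $g$ in a lattice of index at least $h/P$. If some $g$ contributes, this lattice has two independent vectors of length $\ll Y$. It then has $\ll PY^2/h$ points of length $\ll Y$. Hence $W(\sigma)\ll Y^{2.1}h^{-2}$.

Using the first bound for $h\le Y^{0.3}$ and the second for larger $h$, the left side of \eqref{W} is $\ll Y^4P^{-8}\log^4Y+Y^{3.9}$. This suffices, since $Y\ge P^{100}$.
\end{proof}

\end{document}
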